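\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Lcr}{\Lambda_{\mathrm{coroot}}}
\newcommand{\Lcw}{\Lambda_{\mathrm{coweight}}}
\newcommand{\Lw}{\Lambda_{\mathrm{weight}}}
\newcommand{\Brnr}{\mathrm{Br}_{\mathrm{nr}}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question*}{Question}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\begin{document}
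\title{Non-rational moduli spaces of principal bundles\\ from $H^4(BG,\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the unramified Brauer group of every component of the moduli space of semistable $G$-bundles on a curve of genus $g\ge 2$, for every semi-simple group $G$.
It is zero when $G$ is simple, but in general it can be any finite abelian group.
These moduli spaces, which are always unirational, therefore need not be rational, or even stably rational.
Our smallest example has $g=2$ and $G=SL_2^{35}/(\Z/2)^8$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Simple structure groups}

Let $C$ be a smooth connected projective curve over $\C$ of genus $g\ge 2$, and let $G$ be a connected semi-simple complex algebraic group.
The moduli space of semistable $G$-bundles on $C$ has one component $M_G^\delta$ for each $\delta\in\pi_1(G)$.
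Each component is a normal projective variety \cite{Ram}, and is unirational as a consequence of uniformization by the affine Grassmannian \cite{KNR,DS}.
This leads to a long-standing question:

\begin{question*}
Are the varieties $M_G^\delta$ rational, or at least stably rational?
\end{question*}

There is some positive evidence.
In genus two, $M_{SL_2}$ is $\mathbb P^3$ \cite{NR69}.
In every genus, the closely related moduli spaces of vector bundles with fixed determinant are rational when the rank and the degree are coprime \cite{KS}.

The classical way of showing that a unirational variety is not stably rational, due to Artin and Mumford \cite{AM}, is to find a non-zero element of its \emph{unramified Brauer group} $\Brnr$, the Brauer group of a smooth projective model.
For moduli spaces of bundles, this group was shown to vanish by Nitsure for $SL_2$ \cite{Nit}, and by Biswas, Hogadi and Holla for $SL_r$ and $PGL_r$ \cite{BHH1,BHH2}.
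We extend these results:

\begin{theorem}\label{thm:vanishing}
If $\pi_1(G)$ can be generated by $2g$ elements, or is elementary abelian of rank less than $4g$, then $\Brnr(M_G^\delta)=0$ for all $\delta$.
In particular, this holds when $G$ is simply connected, and when the Lie algebra of $G$ is simple.
\end{theorem}

Our aim is to compute $\Brnr(M_G^\delta)$ with no hypothesis on $G$, and to deduce that the answer to the question is \emph{no}.
To our knowledge, no non-rational $M_G^\delta$ was known before.

\subsection{Semi-simple structure groups}

Let $\tilde G=G_1\times\ldots\times G_n$ be the universal cover of $G$, with simple factors $G_i$.
Let $Z=\bigoplus Z_i=\Lcw/\Lcr$ be its centre, written additively, and let $\pi:=\pi_1(G)\subset Z$.
A \emph{level} is an element $k\in H^4(B\tilde G,\Z)\cong\Z^n$.

Our method is taken from Henriques' classification of chiral WZW models \cite{Hen}.
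There, restriction to a maximal torus identifies a level with an even Weyl-invariant form $\langle\,\,,\,\rangle_k$ on $\Lcr$.
The centre is identified with the set of sharp corners $\omega$ of the Weyl alcove, and the numbers $\frac12\langle\omega,\omega\rangle_k$ modulo $\Z$ measure the failure of $k$ to descend to $BG$.
We will need their polarization
\[
\langle\,\,,\,\rangle_k:Z\times Z\to\Q/\Z,
\]
which is well defined because $\langle\Lcw,\Lcr\rangle_k\subset\Z$ \cite[\S7]{Hen}.

Let $\Sym^2\pi:=(\pi\otimes\pi)/(y\otimes z-z\otimes y)$.
Each level defines a homomorphism $\Sym^2\pi\to\Q/\Z$ by $yz\mapsto\langle y,z\rangle_k$.

\begin{definition}
Let $\delta\in\pi$. A level $k$ is ``$\delta$-neutral'' if $\langle\delta,z\rangle_k=0$ for all $z\in Z$.
Let $K^\delta\subset\Sym^2\pi$ be the common kernel of the $\delta$-neutral levels.
Let $K^\delta_r\subset K^\delta$ be the subgroup generated by those elements of $K^\delta$ which can be written as $y_1z_1+\ldots+y_rz_r$ with $y_j,z_j\in\pi$.
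\end{definition}

The individual terms $y_jz_j$ are not required to lie in $K^\delta$.
Our main theorem is:

\begin{theorem}\label{thm:main}
For every semi-simple group $G$, every $\delta\in\pi_1(G)$, and every curve of genus $g\ge2$,
\[
\Brnr(M_G^\delta)\,\cong\,\Hom\big(K^\delta/K^\delta_{2g},\,\Q/\Z\big).
\]
\end{theorem}

When $\tilde G$ is a power of $SL_p$, the group $K^\delta$ is the space of quadrics through a finite set of points in a projective space over $\F_p$.
The theorem then asks whether that space is spanned by quadrics of small rank, and it is easy to arrange that it is not:

\begin{theorem}\label{thm:examples}
Fix $g\ge 2$ and a prime $p$. Each of the following statements holds simultaneously for all curves of genus $g$.
\begin{enumerate}
\item[(a)] There is a central quotient $G$ of a power of $SL_p$ with $\Brnr(M_G^\delta)\cong\Z/p$ for every $\delta$.
No component of the moduli space of $G$-bundles is stably rational, or even retract rational.
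\item[(b)] There is a group $G=SL_p^{\,n}/(\Z/p)^{4g}$, with $n=2g(4g+1)-1$, such that $\Brnr(M_G^0)\cong\Z/p$.
\item[(c)] Every finite abelian group is isomorphic to $\Brnr(M_G^0)$ for some semi-simple group $G$.
\end{enumerate}
\end{theorem}

Part (b) shows that the bound $4g$ in Theorem~\ref{thm:vanishing} is sharp.\medskip

Several ingredients of the proof have a history.
The Picard groups of these moduli stacks, and the role of the pairing $\langle\,\,,\,\rangle_k$ in computing them, are the subject of \cite{BLS}.
Biswas and Holla \cite{BH} studied the Brauer groups of the moduli stack and of the regularly stable locus for semi-simple $G$; our Proposition~\ref{prop:H2} is a homological version of their computation.
The idea of detecting unramified classes on decomposable bivectors is due to Saltman \cite{Sal} and Bogomolov \cite{Bog}.
The families that we use to detect ramification generalize the Prym varieties of \cite{NR75}, and are related to the almost commuting elements of \cite{BFM}.
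What is new here is the determination of the unramified classes, and the examples.

\section{Unramified Brauer classes}

All varieties are irreducible and defined over $\C$.
We identify $\Q/\Z$ with the group of roots of unity.
For a variety $Y$, the group $\Brnr(Y)\subset\Br(\C(Y))$ consists of the classes whose residue vanishes at every discrete valuation of $\C(Y)$ trivial on $\C$.
We use the following standard facts \cite{CTS}.
\begin{enumerate}
\item[(B1)] A purely transcendental extension of function fields induces an injection on $\Br$ and a bijection on $\Brnr$.
A retract rational variety, and in particular a stably rational one, has $\Brnr=0$.
\item[(B2)] If $Y$ is smooth, then $\Brnr(Y)\subset\Br(Y)\subset\Br(\C(Y))$, and $\Br(Y)$ is the cokernel of $\Pic(Y)\otimes\Q/\Z\to H^2(Y,\Q/\Z)$.
\item[(B3)] Pullback along any morphism of smooth varieties preserves unramified classes.
\end{enumerate}
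For a finite abelian group $A$, we have $H_2(A,\Z)=\wedge^2A$ and $H^2(A,\Q/\Z)=\Hom(\wedge^2A,\Q/\Z)$.
We need two well-known residue computations.

\begin{lemma}\label{lem:residue}
(a) Let $R$ be a smooth variety. If $\alpha\in H^2(R\times\C^\times,\Q/\Z)$ has unramified Brauer class, then $\alpha$ vanishes on the torus $\gamma\times S^1$ for every loop $\gamma$ in $R$.

(b) Let $F$ be a function field over $\C$, and let $L/F$ be a finite Galois extension with abelian group $A$.
Let $v$ be a discrete valuation of $F$ trivial on $\C$, with inertia and decomposition groups $I\subset D\subset A$.
The image of $\alpha\in H^2(A,\Q/\Z)$ in $\Br(F)$ has zero residue at $v$ if and only if $\alpha(a\wedge b)=0$ for all $a\in I$ and $b\in D$.
\end{lemma}

\begin{proof}
(a) Up to sign, the residue along $R\times\{0\}$ is the slant product of $\alpha$ with the circle.
This is an element of $H^1(R,\Q/\Z)$, and that group injects into $H^1(\C(R),\Q/\Z)$.

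(b) The completion of $F$ is $\kappa((t))$, where $\kappa\supset\C$ is the residue field.
Its absolute Galois group is $\mathrm{Gal}_\kappa\times\hat\Z$, and the residue is again the slant product with the generator of the second factor.
This product of groups maps onto $D$, and $1\in\hat\Z$ maps to a generator $a$ of $I$.
So the residue is, up to sign, the pullback of the character $\alpha(a\wedge-)$ along the surjection $\mathrm{Gal}_\kappa\to D/I$.
\end{proof}

\section{Levels and characteristic numbers}

Let $\bar G:=\tilde G/Z$ be the adjoint group, and let $T\subset\tilde G$ and $\bar T=T/Z$ be maximal tori.
Their cocharacter lattices are $\Lcr$ and $\Lcw$.
The restriction of a level $k$ to $BT$ is the quadratic form $\frac12\langle X,X\rangle_k$, and the basic inner products of the $n$ simple factors form a basis of $H^4(B\tilde G,\Z)$ \cite[\S3]{Hen}.
As in that paper, we use the fibration
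\begin{equation}\label{eq:fibration}
B\tilde G\,\to\, B\bar G\,\to\, K(Z,2).
\end{equation}
Its fibre is $3$-connected, and $\pi_4(B\tilde G)=\Z^n$ is dual to the group of levels.

A topological $\bar G$-bundle $P$ on a space $M$ has a class $o(P)\in H^2(M,Z)$, which obstructs lifting it to $\tilde G$.
A level extends uniquely to a class in $H^4(B\bar G,\Q)$.
So if $M$ is a closed oriented $4$-manifold, we get characteristic numbers $\nu_k(P)\in\Q$.
We write $\nu(P)\in\Q^n$ for their values on the above basis.

Each level defines an alternating form on $H^1(C,Z)$:
\[
e_k(a\wedge b):=\int_C\langle a\cup b\rangle_k\,\in\,\Q/\Z.
\]
Let $\Sigma$ be a closed connected oriented surface, and let $s_j,t_j$ be a symplectic basis of $H^1(\Sigma,\Z)$.
Write $[C]$ and $[\Sigma]$ for the positive generators of $H^2$ of the two surfaces.

\begin{proposition}\label{prop:nu}
Let $P$ be a $\bar G$-bundle on $C\times\Sigma$, and write
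\[
o(P)=\delta[C]+\sum\nolimits_j(a_js_j+b_jt_j)+c[\Sigma]
\]
with $\delta,c\in Z$ and $a_j,b_j\in H^1(C,Z)$. Then
\[
\nu_k(P)\,\equiv\,\langle\delta,c\rangle_k-\sum\nolimits_je_k(a_j\wedge b_j)\pmod\Z.
\]
\end{proposition}

\begin{proof}
The cohomology of $C\times\Sigma$ is torsion-free, so $o(P)$ lifts to a class $\tilde o\in H^2(C\times\Sigma,\Lcw)$.
This class defines a $\bar T$-bundle. The induced $\bar G$-bundle $P'$ satisfies $o(P')=o(P)$ and $\nu_k(P')=\frac12\int\langle\tilde o\cup\tilde o\rangle_k$.
Expanding the square gives the right hand side of the formula.
By \eqref{eq:fibration}, the bundles $P$ and $P'$ are isomorphic outside a ball, and differ by an element of $\pi_4(B\tilde G)$.
Hence $\nu_k(P)-\nu_k(P')\in\Z$.
\end{proof}

\section{A smooth model of the moduli space}\label{sec:model}

Let $H$ be a reductive group, not necessarily connected.
The stack $\Bun_H$ of $H$-bundles on $C$ is smooth, and has the homotopy type of $\Map(C,BH)$ \cite{AB,Tel}.
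(The latter statement comes from the contractibility of the space of $\bar\partial$-operators on a smooth bundle, and does not depend on $H$ being connected.)
It will be convenient to replace this stack by a variety.

\begin{lemma}\label{lem:approx}
Let $\cB$ be a connected component of $\Bun_H$, and let $\cB^\circ\subset\cB$ be a non-empty open substack of finite type.
There is a smooth variety $S$ and a morphism $S\to\cB^\circ$ whose base change to any variety is a Zariski locally trivial bundle, with rational $2$-connected fibre.

The classifying map from $S$ to the corresponding component of $\Map(C,BH)$ is surjective on $\pi_1$.
It is bijective on $\pi_1$ and $\pi_2$ if $\cB\setminus\cB^\circ$ has codimension at least two.
\end{lemma}

\begin{proof}
The usual construction by means of Quot schemes presents $\cB^\circ$ as $[U/GL_N]$, with $U$ a smooth variety.
Let $E$ be the variety of $N\times(N+1)$ matrices of rank $N$. It is the complement of a subset of codimension two in an affine space, and so it is rational and $2$-connected.
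Set $S:=(U\times E)/GL_N$.
This is a Zariski locally trivial bundle over $E/GL_N=\mathbb P^N$ with fibre $U$, hence a smooth variety.
The first claim holds because $GL_N$-torsors are Zariski locally trivial.
The second one follows by general position, since $\cB\setminus\cB^\circ$ has real codimension at least two, respectively at least four.
\end{proof}

From now on, we fix $\delta\in\pi\subset Z$, and set
\[
A:=H^1(C,\pi)\,\subset\, H^1(C,Z).
\]
Let $\cB$ be the component of $\Bun_{\bar G}$ on which $o(P)=\delta[C]$.
Apply $\Map(C,-)$ to \eqref{eq:fibration}.
Each component of $\Map(C,K(Z,2))$ has $\pi_1=H^1(C,Z)$, $\pi_2=Z$, and no other homotopy groups.
The fibre is the space of sections of a bundle over $C$ with fibre $B\tilde G$. It is simply connected, with $\pi_2=H^2(C,\pi_4B\tilde G)=\Z^n$.
We get an isomorphism and an exact sequence
\begin{equation}\label{eq:homotopy}
\pi_1(\cB)=H^1(C,Z),\qquad\quad 0\to\Z^n\to\pi_2(\cB)\to Z\to0.
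\end{equation}
Explicitly, a loop is a bundle $P$ on $C\times S^1$. Its class $a$ is given by $o(P)=\delta[C]+as$, where $s$ is the generator of $H^1(S^1,\Z)$.

The isomorphism classes of lifts to $G$ of a bundle in $\cB$ form a torsor under $H^1(C,Z/\pi)=H^1(C,Z)/A$.
They assemble into a finite \'etale cover $\cY\to\cB$.
A loop has trivial monodromy exactly when the bundle on $C\times S^1$ lifts to $G$, that is, when its class lies in $A$.
So $\cY$ is the connected cover with fundamental group $A$.

Choose an open substack $\cB^\circ\subset\cB$ of finite type whose complement has codimension at least two.
This is possible because only finitely many Harder--Narasimhan strata have codimension at most one.
We are free to enlarge $\cB^\circ$ later.
With $S$ as in Lemma~\ref{lem:approx}, let
\[
Y:=S\times_{\cB}\cY.
\]
This is a smooth variety with $\pi_1(Y)=A$ and $\pi_2(Y)=\pi_2(\cB)$.

Since $g\ge2$, the stable $\bar G$-bundles without automorphisms form a dense open substack of $\cB$ \cite[Thm.\,II.6]{Fal}\cite[\S2]{BHof}.
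Its preimage in $\cY$ is the coarse moduli space of the corresponding stable $G$-bundles, which is a dense open subset of $M_G^\delta$.
So $Y$ is stably birational to $M_G^\delta$, and by (B1)
\begin{equation}\label{eq:stable}
\Brnr(M_G^\delta)\cong\Brnr(Y).
\end{equation}

A map from a surface $\Sigma$ to $Y$ determines a $\bar G$-bundle $P$ on $C\times\Sigma$. This gives three homomorphisms
\[
\nu:H_2(Y,\Z)\to\Q^n,\qquad c:H_2(Y,\Z)\to Z,\qquad \beta:H_2(Y,\Z)\to H_2(A,\Z)=\wedge^2A.
\]
In the notation of Proposition~\ref{prop:nu}, they send the class of $\Sigma$ to $\nu(P)$, to $c$, and to $\sum a_j\wedge b_j$.

\begin{proposition}\label{prop:H2}
The map $(c,\beta)$ identifies the torsion subgroup of $H_2(Y,\Z)$ with
\[
\Theta:=\big\{(c,\beta)\in Z\oplus\wedge^2A\,\,\big|\,\,\langle\delta,c\rangle_k=e_k(\beta)\text{ for every level }k\big\}.
\]
This subgroup is the kernel of $\nu$, and evaluation on it gives an isomorphism $\Br(Y)\cong\Hom(\Theta,\Q/\Z)$.
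\end{proposition}

\begin{proof}
Hopf's exact sequence $\pi_2(Y)\to H_2(Y,\Z)\to\wedge^2A\to0$ and \eqref{eq:homotopy} give an exact sequence
\[
\Z^n\,\to\, H_2(Y,\Z)\,\to\, Z\oplus\wedge^2A\,\to\,0.
\]
An element of $\Z^n=\pi_4(B\tilde G)$ is represented by a bundle on $C\times S^2$ which is pulled back from $C$ and then modified on a ball.
So $\nu$ maps the left hand term isomorphically onto $\Z^n\subset\Q^n$.
The right hand term is finite. It follows that $\ker(\nu)$ is the torsion subgroup, and that it maps isomorphically onto the set of pairs $(c,\beta)$ over which $\nu$ is integral.
By Proposition~\ref{prop:nu}, that set is $\Theta$.

We also see that the $n$ components of $\nu$ form a basis of $H^2(Y,\Q)$.
The $i$-th one is a non-zero multiple of the pushforward, along $C\times Y\to Y$, of the second Chern class of the vector bundle associated to the Lie algebra of $G_i$.
It is therefore a rational divisor class.
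So the image of $\Pic(Y)\otimes\Q/\Z$ in $H^2(Y,\Q/\Z)=\Hom(H_2(Y,\Z),\Q/\Z)$ consists of all the homomorphisms that kill torsion.
The last claim now follows from (B2).
\end{proof}

\section{Bundles with an automorphism}

Let us call an element of $\Theta$ \emph{decomposable} if it has the form $(c,a\wedge b)$, with $a,b\in A$.
In this section, we represent every decomposable element by a torus to which Lemma~\ref{lem:residue}(a) applies.
The second circle of that torus will come from an automorphism of finite order.

\subsection{The symmetries of the alcove}

Assume for the moment that $\tilde G$ is simple.
Let $\langle\,\,,\,\rangle$ be the basic inner product on $\mathfrak h_\R=\Lcr\otimes\R$.
We use it to view the weight lattice $\Lw$ as the lattice in $\mathfrak h_\R$ dual to $\Lcr$. It contains $\Lcw$.

The stabilizer of the Weyl alcove in $W\ltimes\Lcw$ is isomorphic to $Z$. An element $z\in Z$ acts by
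\[
X\,\mapsto\, w_zX+\omega_z,
\]
where $w_z\in W$, and where $\omega_z\in\Lcw$ is the sharp corner that represents $z$ (see \cite[\S4.1]{Hen}).
Let $h$ be the Coxeter number, and let $X_0=\rho^\vee/h$ be the point of the alcove at which all the affine simple roots take the same value.
It is an interior point, and it is fixed by $Z$.
Set $x:=\exp(2\pi iX_0)\in T$.
The centralizer of $x$ in $\tilde G$ is $T$.

Let $N\subset\bar G$ be the centralizer of the image of $x$, and let $\tilde N\subset\tilde G$ be its preimage.
The commutator $q(m):=xmx^{-1}m^{-1}$ defines a homomorphism $q:N\to Z$ with kernel $\bar T$.
Since $w_zX_0=X_0-\omega_z$, any representative of $w_z$ lies in $q^{-1}(z)$.
So $q$ identifies $\pi_0(N)$ with $Z$, and the component labelled by $z$ acts on $T$ as $w_z$.
An $N$-bundle $P$ on a space $M$ thus has a class $q(P)\in H^1(M,Z)$, in addition to the class $o(P)\in H^2(M,Z)$ of the induced $\bar G$-bundle.

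When $\tilde G$ is not simple, we define $x$, $N$ and $q$ by taking the product over the simple factors.

\begin{proposition}\label{prop:3mfd}
Let $M=C\times S^1$, and let $u\in H^1(M,Z)$ and $o\in H^2(M,Z)$ satisfy $\int_M\langle u\cup o\rangle_k=0$ for every level $k$.
Then there is a topological $N$-bundle $P$ on $M$ with $q(P)=u$ and $o(P)=o$.
\end{proposition}

\begin{proof}
We may assume that $\tilde G$ is simple. We first treat the case $o=0$.
By a theorem of Kostant \cite[\S8]{Kos}, the image of $x$ in $\bar G$ is conjugate to a lift of a Coxeter element.
So $x$ normalizes a maximal torus $T'\subset\tilde G$, and has no non-zero fixed vectors in its Lie algebra.
The map $t\mapsto xtx^{-1}t^{-1}$ is then an isogeny of $T'$.
As $Z\subset T'$, the abelian group $\tilde N\cap T'$ surjects onto $Z$ under $q$.
Since $H_1(M,\Z)$ is free, $u$ lifts to a homomorphism $H_1(M,\Z)\to\tilde N\cap T'$.
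The associated flat $N$-bundle $P_0$ has $q(P_0)=u$ and lifts to $\tilde N$.

Now let $\pi_1(M)$ act on $\bar T$, $\Lcr$ and $\Lcw$ through $\gamma\mapsto w_{u(\gamma)}$, and denote the resulting local systems by a superscript $u$.
We may twist $P_0$ by any continuous torsor under $\bar T^u$, without changing $q(P_0)$.
Such torsors are classified by $H^2(M,\Lcw^u)$.
As $P_0$ lifts to $\tilde N$, the obstruction class of the twisted bundle is the image in $H^2(M,Z)$ of the class of the torsor.
It therefore suffices to show that $o$ is killed by the connecting map $H^2(M,Z)\to H^3(M,\Lcr^u)$.

Let $B\subset Z$ be the image of $u$, and let $\Lambda_B:=\sum_{y\in B}(w_y-1)\Lcr$.
By Poincar\'e duality, the connecting map becomes, up to sign,
\[
H_1(M,Z)\to H_0(M,\Lcr^u)=\Lcr/\Lambda_B,\qquad
\sum\gamma_j\otimes[\lambda_j]\,\mapsto\,\sum(w_{u(\gamma_j)}-1)\lambda_j,
\]
where $\lambda_j\in\Lcw$.
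If $\sum\gamma_j\otimes[\lambda_j]$ is dual to $o$, then our hypothesis says that $\sum\langle\omega_{u(\gamma_j)},\lambda_j\rangle\in\Z$.
The result follows from Lemma~\ref{lem:lattice} below.
\end{proof}

\begin{lemma}\label{lem:lattice}
Let $\tilde G$ be simple and let $B\subset Z$ be a subgroup.
If $y_j\in B$ and $\lambda_j\in\Lcw$ satisfy $\sum\langle\omega_{y_j},\lambda_j\rangle\in\Z$, then $\xi:=\sum(w_{y_j}-1)\lambda_j$ lies in $\Lambda_B$.
\end{lemma}

\begin{proof}
Let $B$ act on $\Lw\oplus\Z$ by $y\cdot(\lambda,m)=(w_y\lambda+m\omega_y,m)$.
This action preserves the cone over the alcove, and so it permutes the primitive generators of the edges of that cone.
Those generators are the affine fundamental weights, and they form a basis of $\Lw\oplus\Z$.
Hence $H^1(B,\Lw\oplus\Z)=0$.
From the sequence $0\to\Lw\to\Lw\oplus\Z\to\Z\to0$, we conclude that $H^1(B,\Lw)$ is generated by the cocycle $y\mapsto\omega_y$.

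The Weyl group acts trivially on $Z$, so $\xi\in\Lcr$.
We must show that $\xi$ is killed by every homomorphism $\Lcr/\Lambda_B\to\R/\Z$.
Such a homomorphism has the form $\langle\mu,-\rangle$, for some $\mu\in\mathfrak h_\R$ with $(w_y-1)\mu\in\Lw$ for all $y\in B$.
The map $y\mapsto(w_y-1)\mu$ is a cocycle with values in $\Lw$.
After changing $\mu$ by a weight, which does not affect the homomorphism, we may therefore assume that $(w_y-1)\mu=m\omega_y$ for some integer $m$ and all $y\in B$.
Since $\omega_{-y}+\omega_y\in\Lcr$, we get
\[
\langle\mu,\xi\rangle=\sum\big\langle(w_{-y_j}-1)\mu,\lambda_j\big\rangle
=m\sum\langle\omega_{-y_j},\lambda_j\rangle\equiv-m\sum\langle\omega_{y_j},\lambda_j\rangle\equiv0\pmod\Z.\qedhere
\]
\end{proof}

\subsection{Algebraic families}

\begin{proposition}\label{prop:family}
Let $(c,a\wedge b)\in\Theta$, with $a,b\in A$.
There exist a smooth variety $R$, a loop $\gamma$ in $R$, and a morphism $R\times\C^\times\to\cY$, such that the $\bar G$-bundle $P$ on $C\times S^1\times S^1$ determined by the torus $\gamma\times S^1$ satisfies
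\[
o(P)=\delta[C]+as+bt+c\,st\qquad\text{and}\qquad\nu(P)=0.
\]
Here, $s$ and $t$ are the generators of $H^1$ of the two circles.
\end{proposition}

\begin{proof}
On $M=C\times S^1$, let $u:=b+cs$ and $o:=\delta[C]+as$.
Then
\[
\int_M\langle u\cup o\rangle_k=\langle\delta,c\rangle_k-e_k(a\wedge b)=0
\]
for every $k$.
Proposition~\ref{prop:3mfd} provides an $N$-bundle $P_1$ on $M$ with these two classes.
We view it as a loop in $\Map(C,BN)$.
By Lemma~\ref{lem:approx} for the group $N$, there is a smooth variety $R$, an algebraic $N$-bundle on $C\times R$, and a loop $\gamma$ in $R$ over which this bundle is isomorphic to $P_1$.

The image of $x$ in $N$ is central, of some finite order $d$. It defines a central homomorphism $\mu_d\to N$.
Pull our $N$-bundle back to $C\times R\times\C^\times$, and twist it by the $\mu_d$-torsor given by the $d$-th power map of $\C^\times$.
Extending the structure group to $\bar G$, we get a morphism $R\times\C^\times\to\cB$.

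The bundle $P$ on $M\times S^1$ is the mapping torus of the automorphism $x^{\pm1}$ of $P_1$.
A flat bundle on a $2$-torus with holonomies $x$ and $m\in N$ has obstruction class $\pm q(m)$.
This determines the mixed K\"unneth component of the obstruction class on $BN\times S^1$, and shows that $o(P)=o\pm ut$.
After replacing $\mu_d\to N$ by its inverse if necessary, we get the stated formula for $o(P)$.
On the $d$-fold cover of the last circle, $P$ becomes a pullback from the $3$-manifold $M$. So $\nu(P)=0$.

It remains to lift our morphism to $\cY$.
Under $\pi_1(R)\times\Z\to\pi_1(\cB)=H^1(C,Z)$, the loop $\gamma$ maps to $a\in A$, and the generator of $\Z$ maps to $b\in A$.
Replace $R$ by the finite \'etale cover that corresponds to the preimage of $A$ in $\pi_1(R)$.
Then $\gamma$ lifts to a loop, and the morphism lifts to $\cY$.
\end{proof}

\section{The unramified Brauer group of the moduli space}

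Let $\Theta_0\subset\Theta$ be the subgroup generated by the decomposable elements.
Let $\tilde K\subset\wedge^2A$ be the image of $\Theta$, and let $\tilde K_0\subset\tilde K$ be the subgroup generated by the elements of $\tilde K$ of the form $a\wedge b$.
The kernel of $\Theta\to\tilde K$ consists of elements $(c,0)$, which are decomposable. So
\begin{equation}\label{eq:ThetaK}
\Theta/\Theta_0\,\cong\,\tilde K/\tilde K_0.
\end{equation}

Let $\langle\,\,,\,\rangle_i$ and $e_i$ be the forms associated to the basic level of $G_i$, and define positive integers $m_i$ by $\langle\delta,Z_i\rangle_i=\frac1{m_i}\Z/\Z$.
An element $\beta$ lies in $\tilde K$ if and only if $m_ie_i(\beta)=0$ for all $i$.
A level $(k_1,\ldots,k_n)$ is $\delta$-neutral if and only if $m_i$ divides $k_i$ for all $i$.
Hence
\begin{equation}\label{eq:Ktilde}
\tilde K=\{\beta\in\wedge^2A\,|\,e_k(\beta)=0\text{ for every $\delta$-neutral level }k\}.
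\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We will establish isomorphisms
\[
\Brnr(M_G^\delta)\,\cong\,\Brnr(Y)\,\cong\,\Hom(\Theta/\Theta_0,\Q/\Z)\,\cong\,\Hom(K^\delta/K^\delta_{2g},\Q/\Z).
\]
The first one is \eqref{eq:stable}. The last one follows from \eqref{eq:ThetaK} and from Lemma~\ref{lem:sym} below.
For the middle one, by (B2) and Proposition~\ref{prop:H2}, we must show that a character $\chi$ of $\Theta$ defines an unramified class on $Y$ if and only if it kills $\Theta_0$.
For each of the finitely many decomposable elements, choose a family as in Proposition~\ref{prop:family}.
We take $\cB^\circ$ large enough to contain the images of all these families.\smallskip

Suppose that $\chi$ is unramified, and represent it by $\alpha\in H^2(Y,\Q/\Z)$.
Let $R\times\C^\times\to\cY$ be the family chosen for $(c,a\wedge b)$, and let $R':=(R\times\C^\times)\times_{\cY}Y$.
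By Lemma~\ref{lem:approx}, the projection $R'\to R\times\C^\times$ is an isomorphism on $H_2$ and on $H^2$, and induces a purely transcendental extension of function fields.
So the pullback of $\alpha$ to $R'$ comes from a class $\alpha'$ on $R\times\C^\times$.
By (B3) and (B1), the Brauer class of $\alpha'$ is unramified.
By Lemma~\ref{lem:residue}(a), $\alpha'$ vanishes on $\gamma\times S^1$.
Lift the class of that torus to $H_2(R',\Z)$, and push it forward to $Y$.
By Propositions~\ref{prop:family} and~\ref{prop:H2}, the result is the torsion class $(c,a\wedge b)$.
Hence $\chi(c,a\wedge b)=0$.\smallskip

Conversely, suppose that $\chi$ kills $\Theta_0$.
By \eqref{eq:ThetaK}, it comes from a character of $\tilde K$ that kills $\tilde K_0$.
Extend the latter to $\alpha\in\Hom(\wedge^2A,\Q/\Z)=H^2(A,\Q/\Z)$.
The universal cover of $Y$ is a finite \'etale cover with group $A$, and the image of $\alpha$ under the resulting map $H^2(A,\Q/\Z)\to\Br(Y)$ is $\chi$.

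Let $v$ be a discrete valuation of $\C(Y)$ trivial on $\C$, with inertia and decomposition groups $I\subset D\subset A$. Let $a\in I$ and $b\in D$.
If $k$ is $\delta$-neutral, then $e_k\in H^2(A,\Q/\Z)$ kills $\tilde K$, and so its image in $\Br(Y)$ is zero.
The zero class has zero residue, so Lemma~\ref{lem:residue}(b) gives $e_k(a\wedge b)=0$.
By \eqref{eq:Ktilde}, the element $a\wedge b$ lies in $\tilde K$, and hence in $\tilde K_0$.
So $\alpha(a\wedge b)=0$.
By Lemma~\ref{lem:residue}(b) again, $\chi$ has zero residue at $v$.
\end{proof}

\begin{lemma}\label{lem:sym}
There is an isomorphism $\tilde K/\tilde K_0\cong K^\delta/K^\delta_{2g}$.
\end{lemma}

\begin{proof}
Write $A=H\otimes\pi$, where $H=H^1(C,\Z)$ has symplectic basis $f_1,f_1',\ldots,f_g,f_g'$.
Consider the surjection
\[
\phi:\wedge^2A\to\Sym^2\pi,\qquad(f\otimes y)\wedge(f'\otimes z)\mapsto(f\cdot f')\,yz.
\]
The form $e_k$ is the composite of $\phi$ with $yz\mapsto\langle y,z\rangle_k$. So $\tilde K=\phi^{-1}(K^\delta)$, by \eqref{eq:Ktilde}.

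We claim that $\ker(\phi)$ is generated by the elements $(f\otimes y)\wedge(f'\otimes z)$ with $f\cdot f'=0$.
Modulo the tensors $f\otimes f'$ with $f\cdot f'=0$, the group $H\otimes H$ is generated by the $f_j\otimes f_j'$ and the $f_j'\otimes f_j$.
Expanding $(f_j+f_j')\otimes(f_j+f_j')$ gives $f_j'\otimes f_j\equiv-f_j\otimes f_j'$.
Expanding $(f_1+f_j)\otimes(f_1'-f_j')$ gives $f_j\otimes f_j'\equiv f_1\otimes f_1'$.
So the quotient of $\wedge^2A$ by the elements in the claim is generated by the classes of $(f_1\otimes y)\wedge(f_1'\otimes z)$, and these are bilinear and symmetric in $y$ and $z$.
They define an inverse to the map induced by $\phi$, which proves the claim.
In particular, $\ker(\phi)\subset\tilde K_0$.

Finally, if $a=\sum f_j\otimes y_j+f_j'\otimes y_j'$ and $b=\sum f_j\otimes z_j+f_j'\otimes z_j'$, then
\[
\phi(a\wedge b)=\sum_{j=1}^g(y_jz_j'-y_j'z_j).
\]
These are exactly the sums of $2g$ products. Hence $\phi(\tilde K_0)=K^\delta_{2g}$.
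\end{proof}

\section{Quadrics and non-rational examples}

Let $V$ be a free $\Z/m$-module of finite rank, and let $\pi=\Hom(V,\Z/m)$.
Then $\Sym^2\pi$ is the group of homogeneous quadratic polynomials on $V$. We call its elements \emph{quadrics}.
A quadric that vanishes at every point of $V$ is zero, as one sees by evaluating it on basis vectors and on their pairwise sums.

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
By Theorem~\ref{thm:main}, it is enough to show that every element of $\Sym^2\pi$ is a sum of $2g$ products.
If $y_1,\ldots,y_{2g}$ generate $\pi$, then every element has the form $\sum y_jz_j$.
This covers the case of a simple Lie algebra, where $\pi$ is generated by two elements.

Now let $V=\F_p^r$ with $r<4g$. Let $Q$ be a quadric, and let $U\subset V$ be a maximal subspace on which $Q$ vanishes.
Let $U^\perp$ be its orthogonal for the polar form of $Q$.
The form induced by $Q$ on $U^\perp/U$ has no non-trivial zero, so $\dim(U^\perp/U)\le2$ by the Chevalley--Warning theorem.
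Thus $r-2\dim U\le2$, and $U$ has codimension at most $2g$.
The quadric $Q$ lies in the ideal of $U$, and is therefore a sum of $2g$ products.
\end{proof}

Given a subset $\Gamma\subset V$ that generates $V$, evaluation embeds $\pi$ into $(\Z/m)^\Gamma$, the centre of $SL_m^\Gamma$.
Let
\[
G_\Gamma:=SL_m^\Gamma\big/\pi.
\]
The first fundamental coweight of $SL_m$ has square norm $1-\frac1m$.
So the basic level of the factor labelled by $v\in\Gamma$ sends a quadric $F$ to $-F(v)/m\in\Q/\Z$.
If $\delta=0$, or if $m$ is prime, it follows that
\begin{equation}\label{eq:quadrics}
K^\delta=\{\text{quadrics that vanish on }\Gamma\cap\ker(\delta)\}.
\end{equation}

\begin{lemma}\label{lem:quadric}
Let $Q=x_1y_1+\ldots+x_ry_r+Q_0$, where $r\ge2$, the $x_j,y_j$ are part of a system of coordinates on $V$, and $Q_0$ is a quadric in the remaining coordinates.

(a) Every quadric that vanishes at all the zeros of $Q$ in $V$ is a multiple of $Q$.

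(b) If $r>2g$, then no non-zero multiple of $Q$ is a sum of $2g$ products.
\end{lemma}

\begin{proof}
(a) Write $Q=x_1y_1+Q'(z)$, where $z$ stands for all the other coordinates.
The zeros of $Q'$ generate the module of all $z$.
Indeed, they include the basis vectors dual to $x_2$ and $y_2$, and any $z$ can be turned into a zero by setting $x_2=1$ and adjusting $y_2$.

Let $F$ vanish at the zeros of $Q$.
Evaluating at $(1,0,0)$ and $(0,1,0)$ shows that $F$ has no terms $x_1^2$ or $y_1^2$.
After subtracting a multiple of $Q$, we have $F=x_1L(z)+y_1L'(z)+F'(z)$, with $L$ and $L'$ linear.
If $Q'(z)=0$, then evaluating at $(0,0,z)$, $(1,0,z)$ and $(0,1,z)$ gives $L(z)=L'(z)=0$.
So $L=L'=0$.
Evaluating at $(1,-Q'(z),z)$ now gives $F'(z)=0$ for all $z$.

(b) The polar form of a quadric is a homomorphism $V\to\pi$.
For a sum of $2g$ products, its image lies in a subgroup with $4g$ generators.
For $tQ$ with $t\neq0$, its image contains $(t\Z/m)^{2r}$, which needs $2r>4g$ generators.
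\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
(a) Let $V=\F_p^{2r}$ with $r=2g+2$, let $Q=x_1y_1+\ldots+x_ry_r$, and let $\Gamma$ be the set of non-zero zeros of $Q$.
Take $G=G_\Gamma$, and let $\delta\in\pi$.
The subspace $V':=\ker(\delta)$ is the orthogonal of a vector. By Witt's extension theorem, we may assume that this vector lies in the last hyperbolic plane.
So $Q|_{V'}$ has the shape considered in Lemma~\ref{lem:quadric}, with $2g+1$ hyperbolic planes.

By \eqref{eq:quadrics} and Lemma~\ref{lem:quadric}(a), restriction to $V'$ maps $K^\delta$ onto the line spanned by $Q|_{V'}$.
The kernel consists of the products $\delta z$, and so it is contained in $K^\delta_{2g}$.
By Lemma~\ref{lem:quadric}(b), the kernel also contains $K^\delta_{2g}$.
Thus $K^\delta/K^\delta_{2g}\cong\Z/p$, and we conclude by Theorem~\ref{thm:main} and (B1).\smallskip

(b) Let $V=\F_p^{4g}$, and let $Q=x_1y_1+\ldots+x_{2g-1}y_{2g-1}+Q_0$, where $Q_0$ is the norm form of $\F_{p^2}$.
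This form is non-degenerate, of Witt index $2g-1$.
A sum of $2g$ products vanishes on a subspace of dimension at least $2g$, so no non-zero multiple of $Q$ is such a sum.

The space of quadrics has dimension $n+1=2g(4g+1)$.
By Lemma~\ref{lem:quadric}(a), there is a set $\Gamma$ of $n$ zeros of $Q$ on which only the multiples of $Q$ vanish.
It spans $V$, since otherwise the square of a non-zero linear form would vanish on it.
For $G=G_\Gamma$, we get $K^0=\F_pQ$ and $K^0_{2g}=0$.\smallskip

(c) Let $V=(\Z/m)^{2r}$ with $r=2g+1$, and let $\Gamma$ be the set of non-zero zeros of $x_1y_1+\ldots+x_ry_r$.
For $G=G_\Gamma$, Lemma~\ref{lem:quadric} gives $K^0\cong\Z/m$ and $K^0_{2g}=0$. So all cyclic groups occur.

It remains to check that $K^0/K^0_{2g}$ is additive under products of groups.
We have
\[
\Sym^2(\pi'\oplus\pi'')=\Sym^2\pi'\,\oplus\,(\pi'\otimes\pi'')\,\oplus\,\Sym^2\pi''.
\]
The middle summand is generated by products that are killed by all levels, so it lies in $K^0_{2g}$.
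The inclusions of the two outer summands, and the projections onto them, preserve both the condition that defines $K^0$ and the property of being a sum of $2g$ products.
Additivity follows.
\end{proof}

\begin{remark*}
For $g=p=2$, part (b) gives $G=SL_2^{35}/(\Z/2)^8$.
In that case, $M_G^0$ is the $105$-dimensional variety $(\mathbb P^3)^{35}/(\Z/2)^{32}$.
It is stably birational to the quotient of a vector space by a finite $2$-group of nilpotency class two, and its non-rationality can also be deduced from Bogomolov's formula \cite{Bog}.
\end{remark*}

\section{Conclusion}

The levels of $\tilde G$ induce pairings on $\pi_1(G)$.
We have shown that the unramified Brauer group of $M_G^\delta$ is dual to the group of quadratic relations satisfied by the $\delta$-neutral pairings, modulo the relations of length at most $2g$.
In particular, it depends on the curve only through its genus.
In every genus $g\ge 2$, there are semi-simple groups for which it is non-zero on all components, and so moduli spaces of principal bundles are not stably rational in general.

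Our examples need a fundamental group whose rank grows with the genus.
We have not decided whether $M_G^\delta$ is stably rational when $G$ is simple, for instance when $G=SL_2$ and $g\ge3$.
Theorem~\ref{thm:vanishing} shows that the Brauer group gives no obstruction in that case.

\begin{thebibliography}{99}

\bibitem{AM} M.~Artin and D.~Mumford.
Some elementary examples of unirational varieties which are not rational.
\emph{Proc. London Math. Soc.} 25 (1972).

\bibitem{AB} M.~F. Atiyah and R.~Bott.
The Yang--Mills equations over Riemann surfaces.
\emph{Philos. Trans. Roy. Soc. London Ser. A} 308 (1983).

\bibitem{BLS} A.~Beauville, Y.~Laszlo and C.~Sorger.
The Picard group of the moduli of $G$-bundles on a curve.
\emph{Compositio Math.} 112 (1998).

\bibitem{BHof} I.~Biswas and N.~Hoffmann.
Poincar\'e families of $G$-bundles on a curve.
\emph{Math. Ann.} 352 (2012).

\bibitem{BHH1} I.~Biswas, A.~Hogadi and Y.~I. Holla.
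The Brauer group of desingularization of moduli spaces of vector bundles over a curve.
\emph{Cent. Eur. J. Math.} 10 (2012).

\bibitem{BHH2} I.~Biswas, A.~Hogadi and Y.~I. Holla.
Unramified Brauer group of the moduli spaces of $PGL_r(\C)$-bundles over curves.
\emph{Cent. Eur. J. Math.} 12 (2014).

\bibitem{BH} I.~Biswas and Y.~I. Holla.
Brauer group of moduli of principal bundles over a curve.
\emph{J. Reine Angew. Math.} 677 (2013).

\bibitem{Bog} F.~A. Bogomolov.
The Brauer group of quotient spaces by linear group actions.
\emph{Math. USSR-Izv.} 30 (1988).

\bibitem{BFM} A.~Borel, R.~Friedman and J.~W. Morgan.
Almost commuting elements in compact Lie groups.
\emph{Mem. Amer. Math. Soc.} 157 (2002).

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and A.~N. Skorobogatov.
\emph{The Brauer--Grothendieck group}.
Springer, 2021.

\bibitem{DS} V.~G. Drinfeld and C.~Simpson.
$B$-structures on $G$-bundles and local triviality.
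\emph{Math. Res. Lett.} 2 (1995).

\bibitem{Fal} G.~Faltings.
Stable $G$-bundles and projective connections.
\emph{J. Algebraic Geom.} 2 (1993).

\bibitem{Hen} A.~Henriques.
The classification of chiral WZW models by $H^4_+(BG,\Z)$.
In \emph{Lie algebras, vertex operator algebras, and related topics}, Contemp. Math. 695 (2017).

\bibitem{KS} A.~King and A.~Schofield.
Rationality of moduli of vector bundles on curves.
\emph{Indag. Math.} 10 (1999).

\bibitem{Kos} B.~Kostant.
The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group.
\emph{Amer. J. Math.} 81 (1959).

\bibitem{KNR} S.~Kumar, M.~S. Narasimhan and A.~Ramanathan.
Infinite Grassmannians and moduli spaces of $G$-bundles.
\emph{Math. Ann.} 300 (1994).

\bibitem{NR69} M.~S. Narasimhan and S.~Ramanan.
Moduli of vector bundles on a compact Riemann surface.
\emph{Ann. of Math.} 89 (1969).

\bibitem{NR75} M.~S. Narasimhan and S.~Ramanan.
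Generalised Prym varieties as fixed points.
\emph{J. Indian Math. Soc.} 39 (1975).

\bibitem{Nit} N.~Nitsure.
Cohomology of desingularization of moduli space of vector bundles.
\emph{Compositio Math.} 69 (1989).

\bibitem{Ram} A.~Ramanathan.
Moduli for principal bundles over algebraic curves I, II.
\emph{Proc. Indian Acad. Sci. Math. Sci.} 106 (1996).

\bibitem{Sal} D.~J. Saltman.
Noether's problem over an algebraically closed field.
\emph{Invent. Math.} 77 (1984).

\bibitem{Tel} C.~Teleman.
Borel--Weil--Bott theory on the moduli stack of $G$-bundles over a curve.
\emph{Invent. Math.} 134 (1998).

\end{thebibliography}

\end{document}
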